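\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Can Noise Induce Order in a Fluid?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that a strong additive noise acting on a single mode destroys chaos in the Lorenz system, in two dimensional Rayleigh--B\'enard convection, and in the two dimensional Navier--Stokes equations on a non-square torus or a planar domain with free boundary condition. For all parameters and every body force, the top Lyapunov exponent becomes negative and any two solutions driven by the same noise converge exponentially. For the Lorenz system we also prove that the exponent is positive at smaller amplitudes, with bounded noise at the classical parameters and with white noise at large Rayleigh number. The mechanism differs from the one known for interval maps: the noise concentrates the remaining variables instead of spreading them.

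\smallskip
\noindent \keywordsname: Noise-induced order, Synchronization by noise, Lyapunov exponents, Lorenz system, Navier--Stokes equations
\end{abstract}

\maketitle

\section{Introduction}

A chaotic system shows \textbf{Noise Induced Order} when a strong enough additive noise makes its top Lyapunov exponent negative. Matsumoto and Tsuda \cite{MT} found the effect numerically in an interval map, and it was proved for their map, with computer assistance, in \cite{GMN}. Nisoli \cite{Ni} gave a general sufficient condition for interval maps, which Blumenthal and Nisoli \cite{BN} extended to skew products. In these last two papers the phase space is compact, a strong noise makes the stationary measure almost uniform, and order appears if the map contracts on average. The last section of \cite{BN} asks for examples that are not skew products, and points out that flows are a further difficulty.

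The flow for which the question has been studied most is the Lorenz system
\begin{equation}\label{eq:lorenz}
\dot x=\sigma(y-x),\qquad \dot y=x(\rho-z)-y,\qquad \dot z=xy-bz .
\end{equation}
Maritan and Banavar \cite{MB} reported that its orbits merge under a strong common noise. After some controversy this was confirmed numerically for unbiased noise \cite{TMHP,ZK}. Flandoli, Gess and Scheutzow \cite{FGS} proved that strong noise synchronizes vector fields which contract outside a ball, and left the Lorenz system as an open problem.

Neither of these mechanisms is available in equations of hydrodynamic type. Their nonlinearity preserves volume, and a stronger force means a higher Reynolds number. Indeed the rigorous results point the other way. Strong noise creates chaos in the Lorenz 96 model \cite{BBP}, and it destabilizes \eqref{eq:lorenz} when it acts on $z$ and $\rho<1$ \cite{CH,HS,LS}. For the Navier--Stokes equations, synchronization is classical when the viscosity is large compared with the force \cite{Mat}.

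We show that a strong noise on the \emph{largest scale of the velocity} does induce order, whatever the parameters. In \eqref{eq:lorenz} this scale is the variable $x$, so we solve the problem of \cite{FGS} when the strong noise acts on $x$; an arbitrary fixed white noise may act on all three variables as well. We prove that the same happens in the convection equations of which \eqref{eq:lorenz} is a truncation, and in the two dimensional Navier--Stokes equations with any viscosity and any force. We know of no earlier proof for any of the three.

The reason is that the largest scale cannot pass its energy to the other modes, and can only rotate them. A fast rotation averages out the forces and the interactions that sustain chaos, and the other modes collapse onto a set where the equation contracts. This is a form of the localization of orbits that Matsumoto and Tsuda listed among the signs of Noise Induced Order.

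Several of the ideas we use are known. The stability of the largest scale is due to Arnold and Marchioro \cite{AK,Ma}; it rules out turbulence when \emph{no other} mode is forced, with noise too \cite{HS}. A fast linear term can reduce the Navier--Stokes attractor to a point, as shown for the $\beta$ effect in \cite{AW} and for a large mean flow in \cite{CMTZ}. Stabilization by fast rotations goes back to \cite{ACW}, and the role of continuous spectrum to \cite{CKRZ}; see \cite{LX} for the Kolmogorov flow. Identity \eqref{eq:taylor} below is the conservation of wave activity \cite{MSh}. Our lower bound for white noise starts from the Fisher information identity and the compactness argument of \cite{BBP}, although their hypothesis of uniform hypoellipticity fails here.

\subsection{Statement of the results}

The noise is $\xi\,dL$, where $\xi>0$ is the \textbf{amplitude} and $L$ is one of two real processes:
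\begin{itemize}
\item \textbf{white noise}: $L$ is a standard Brownian motion;
\item \textbf{kicks}: $L_t=\sum_{1\le n\le t/\tau}\Omega_n$, where $\tau>0$ and the $\Omega_n$ are bounded i.i.d.\ random variables with a density.
\end{itemize}
With kicks in a direction $e$, a flow $\Phi_t$ becomes the random map $X_n=\Phi_\tau(X_{n-1})+\xi\Omega_n e$, which is the type of system studied in \cite{Ni}. We write $D_t$ for the solution operator of the equation linearized along a solution $X_t$.

\begin{definition}
A random system is \textbf{ordered at rate $r>0$} if, for any two initial conditions, the solutions $X_t,X'_t$ driven by the same noise satisfy almost surely
\[
\limsup_{t\to\infty}\frac1t\log\|D_t\|\le -r,\qquad
\limsup_{t\to\infty}\frac1t\log|X_t-X'_t|\le -r .
\]
\end{definition}

An ordered system has at most one stationary measure, and its top Lyapunov exponent is at most $-r$.

Our general result concerns a state $(x,w)\in\R^d\times H$, where $H$ is a real separable Hilbert space with norm $|\cdot|$, and the equations
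\begin{equation}\label{eq:system}
\begin{aligned}
dx&=(-\gamma x+g(w))\,dt+\xi e_1\,dL+d\zeta^0,\\
dw&=(-J_xw-Aw-B(w,w)+f)\,dt+d\zeta^1 .
\end{aligned}
\end{equation}
Here $J_x=\sum_i x_iJ_i$, and we put $J=J_1$. The operator $A$ is positive and self-adjoint, and $V=D(A^{1/2})$ has the norm $\|v\|=|A^{1/2}v|$. The $J_i$ are bounded operators from $V$ to $H$.

\begin{definition}\label{def:nonres}
A \textbf{corrector} is a bounded symmetric operator $S$ on $H$ which is also bounded on $V$ and satisfies $|\la Sv,Jv\ra|\le C|v|^2$ on $V$. A quadratic form $q$ on $V$ is \textbf{non-resonant} if for every $\eps>0$ there is a corrector $S$ with
\[
|q(v)-\la Sv,Jv\ra|\le\eps\|v\|^2\qquad\text{for all }v\in V .
\]
\end{definition}

As in \cite{Ni}, we separate the deterministic hypotheses from the random ones.

\begin{theorem}\label{thm:main}
Suppose that
\begin{enumerate}
\item[D1] $\gamma>0$, $A$ has compact inverse and smallest eigenvalue $\kappa$, $f\in V'$, and $g:H\to\R^d$ is a continuous polynomial of degree at most two;
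\item[D2] $\la J_iv,v\ra=0$, and $B:V\times V\to H$ is bilinear with
\[
\la B(u,v),v\ra=0,\qquad |B(u,v)|\le C|u|^{1/2}\|u\|^{1/2}\|v\| ;
\]
\item[D3] for every $k\in\ker J$ we have $J_ik=0$ for all $i$, and the form $v\mapsto\la B(v,v),k\ra$ is non-resonant;
\item[R1] $L$ is white noise or kicks, and $\zeta=(\zeta^0,\zeta^1)$ is a Wiener process in $\R^d\times H$, possibly zero, independent of $L$ and of $\xi$;
\item[R2] either $\zeta^1=0$, or the form $v\mapsto\dist_H(v,\ker J)^2$ is non-resonant.
\end{enumerate}
Then, for every $r<\min(\gamma,\kappa)$, the system \eqref{eq:system} is ordered at rate $r$ for all large $\xi$.
\end{theorem}

No hypothesis restricts the size of $f$, $\zeta$ or $B$. Hypothesis D1 is dissipativity, and D2 says that $x$ acts on $w$ by isometries. A non-resonant form is almost a time derivative along the fast motion $\dot v=Jv$. Thus D3 says that on average this motion exchanges no energy with its fixed points. Hypothesis R2 prevents the additional noise from exciting oscillations that do not mix.

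The consequences for the models are the next three theorems.

\begin{theorem}[Lorenz system]\label{thm:lorenz}
Let $\sigma,b,\rho>0$, and add $\xi\,dL$ to the first equation of \eqref{eq:lorenz}.
\begin{enumerate}
\item For every $r<\min(\sigma,1,b)$ the system is ordered at rate $r$ for all large $\xi$. This remains true if we also add an independent white noise in $\R^3$ with any fixed covariance.
\item Let $(\sigma,b,\rho)=(10,8/3,28)$ and let $L$ be kicks. There are $\lambda_0>0$ and a neighbourhood of the Lorenz attractor such that, for all small $\xi$, every orbit starting there satisfies $\liminf_{t\to\infty} t^{-1}\log\|D_t\|\ge\lambda_0$.
\item Let $L$ be white noise. For every $\xi>0$ there is a unique stationary measure; call its top Lyapunov exponent $\lambda_\rho(\xi)$. For fixed $\sigma$, $b$ and $c\ge\sqrt{2b\sigma}$,
\[
\lim_{\rho\to\infty}\lambda_\rho(c\sqrt\rho)=+\infty .
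\]
\end{enumerate}
\end{theorem}

Items (1) and (2) give the transition from chaos to order for the classical Lorenz attractor. Items (1) and (3) give, for all $\sigma,b$ and all large $\rho$, amplitudes $\xi_1<\xi_2$ with $\lambda_\rho(\xi_1)>0>\lambda_\rho(\xi_2)$ for the unique stationary measure. This is the sign change required in \cite{Ni}.

Next let $M$, with coordinates $(y_1,y_2)$, be one of the following:
\begin{itemize}
\item a bounded, smooth, simply connected planar domain, with the free boundary condition $\psi=\omega=0$;
\item the torus $\R/2\pi a\mathbb Z\times\R/2\pi\mathbb Z$ with $0<a<1$, all functions having mean zero.
\end{itemize}
Let $\mu$ be the first eigenvalue of $-\Delta$ and $e$ an eigenfunction; on the torus $\mu=1$ and $e=\sin y_2$. With $\{u,v\}=\partial_2u\,\partial_1v-\partial_1u\,\partial_2v$, the Navier--Stokes equations for the vorticity $\omega\in L^2(M)$ are
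\begin{equation}\label{eq:ns}
d\omega+(\{\psi,\omega\}-\nu\Delta\omega)\,dt=f\,dt+d\zeta+\xi e\,dL,\qquad -\Delta\psi=\omega .
\end{equation}

\begin{theorem}[Navier--Stokes equations]\label{thm:ns}
Let $\nu>0$ and $f\in H^{-1}(M)$. On the torus let $\zeta$ be any $L^2$-valued Wiener process independent of $L$; on a domain let $\zeta=0$. For every $r<\nu\mu$, equation \eqref{eq:ns} is ordered at rate $r$ for all large $\xi$.
\end{theorem}

So on a non-square torus one additional Brownian motion removes any chaos that a steady force and an additive white noise can produce. Positivity of the exponent on rectangular tori is the subject of \cite{SA}, which we do not use. Proposition \ref{prop:sign} gives a simple example in which the exponent changes sign.

Finally let $M=(0,\ell)\times(0,1)$, and let $e=\sin(\pi y_1/\ell)\sin(\pi y_2)$ be the roll whose amplitude is the variable $x$ of Lorenz. The convection equations are
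\begin{equation}\label{eq:rb}
d\omega+(\{\psi,\omega\}-\mathrm{Pr}\,\Delta\omega)\,dt=\mathrm{Pr}\,\mathrm{Ra}\,\partial_1T\,dt+\xi e\,dL,\qquad
\partial_tT+\{\psi,T\}=\Delta T,
\end{equation}
with $-\Delta\psi=\omega$. The walls are stress-free, that is, $\psi=\omega=0$. The sides are insulated, $T=1/2$ at the bottom and $T=-1/2$ at the top. The phase space is $L^2\times L^2$.

\begin{theorem}[Convection]\label{thm:rb}
For all $\ell,\mathrm{Pr}>0$ there is $r>0$ such that, for every $\mathrm{Ra}>0$, the system \eqref{eq:rb} is ordered at rate $r$ for all large $\xi$.
\end{theorem}

\begin{remark}
We do not treat strong noise in the $y$ equation of \eqref{eq:lorenz}, which is the case simulated in \cite{TMHP}, or isotropic noise. We do not prove positivity for small white noise at the classical parameters, or continuity of the exponent in $\xi$. The square torus and no-slip walls are not covered. The only computer assisted input is Tucker's theorem, used in Theorem \ref{thm:lorenz}(2).
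\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:avg} proves an averaging lemma and deduces that $w$ is localized near $\ker J$. Section \ref{sec:proof} shows that localization implies order, which proves Theorem \ref{thm:main}. Section \ref{sec:models} treats the three models.

\section{Averaging along the noise}\label{sec:avg}

In this section we assume D1, D2 and R1. Put
\[
Z_t=\int_0^te^{-\gamma(t-s)}dL_s,\qquad \hat x=x-\xi Ze_1,
\]
so that $d\hat x=(-\gamma\hat x+g(w))\,dt+d\zeta^0$ and $J_x=\xi ZJ+J_{\hat x}$. The usual Galerkin argument for the two dimensional Navier--Stokes equations \cite[Chapter 2]{KS} gives unique global solutions with $w\in C([0,\infty);H)\cap L^2_{loc}([0,\infty);V)$, and It\^o's formula for $|w|^2$. A corrector $S$ extends to $V'$ by duality, so polarization gives It\^o's formula for $\la Sw,w\ra$.

\subsection{Generalities on time averages}
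We write
\[
\Av(h)=\limsup_{t\to\infty}\frac1t\int_0^t h_s\,ds .
\]
This is subadditive and satisfies H\"older's inequality. Bounds on $\Av$ hold almost surely, for each initial condition. Constants, and the thresholds implicit in ``large $\xi$'', are deterministic and do not depend on the initial conditions. Constants never depend on $\xi$.

The large noise limit uses $L$ only through the next lemma, which provides a Lipschitz substitute for $1/Z$.

\begin{lemma}\label{lem:eta}
For every $\eps>0$ there is an adapted process $\eta$ with $|\eta|+|\dot\eta|\le C_\eps$ and $\Av(|1-\eta Z|^2)\le\eps^2$.
\end{lemma}
\begin{proof}
Let $\chi(z)=z/(z^2+m^{-2})$, set $Z_s=0$ for $s<0$, and define $\eta_t=\delta^{-1}\int_{t-\delta}^t\chi(Z_s)\,ds$. Then $|\eta|\le m$ and $|\dot\eta|\le m/\delta$.

Extend $L$ to negative times, let $Z^*_t=\int_{-\infty}^te^{-\gamma(t-s)}dL_s$, and define $\eta^*$ from $Z^*$ in the same way. Both $Z-Z^*$ and $\eta-\eta^*$ decay exponentially. The ergodic theorem for the shift by $\tau$, with $\tau=1$ for white noise, gives
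\[
\Av(|1-\eta Z|^2)=\frac1\tau\int_0^\tau\Ex|1-\eta^*_tZ^*_t|^2\,dt .
\]
As $\delta\to0$ this tends to $\tau^{-1}\int_0^\tau\Ex\,(1+m^2(Z_t^*)^2)^{-2}\,dt$, by dominated convergence. Since $Z^*_t$ has a density, the last quantity tends to $0$ as $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:bounds}
For every $n$ we have $\Av(\|w\|^2+|w|^{n}+|\hat x|^{n})\le C_n$. Moreover $|w_t|^2=o(t)$ almost surely.
\end{lemma}
\begin{proof}
Let $Q$ be the covariance of $\zeta^1$. By D2,
\[
d|w|^2+2\|w\|^2dt=(2\la f,w\ra+\tr Q)\,dt+2\la w,d\zeta^1\ra ,
\]
in which $\xi$ does not appear. Hence, for $n\ge1$ and some $c_n>0$,
\begin{align*}
d|w|^{2n}&\le(C_n-c_n|w|^{2n-2}\|w\|^2)\,dt+dM,\\
d|\hat x|^{2n}&\le(C_n(1+|w|^{4n})-c_n|\hat x|^{2n})\,dt+dM' ,
\end{align*}
where $M,M'$ are local martingales. It follows that all moments of $|w_t|$ and $|\hat x_t|$ are bounded in time. So $M_t$ and $M'_t$ have variance $O(t)$, and are $o(t)$ almost surely by Doob's inequality and the Borel--Cantelli lemma. Integrating the inequalities gives the bounds on the averages, and also $|w_t|^4=O(t)$.
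\end{proof}

\subsection{Non-resonant forms}
The non-resonant forms make up a linear space, which is closed in the norm $\sup_{\|v\|=1}|q(v)|$. Strong noise makes their time averages small.

\begin{lemma}\label{lem:avg}
Let $p\in V$, let $q$ be non-resonant and let $\eps>0$. For all large $\xi$,
\[
\Av\big(\la p,Jw\ra+q(w)\big)\le\eps .
\]
\end{lemma}
\begin{proof}
Since $\Av(\|w\|^2)\le C$, we may assume $q(v)=\la Sv,Jv\ra$ for a corrector $S$. Put
\[
\beta=\la p,w\ra+\tfrac12\la Sw,w\ra,\qquad \Gamma=\la p+Sw,Jw\ra .
\]
As $\la p,Jw\ra=-\la Jp,w\ra$, we have $|\beta|+|\Gamma|\le C(1+|w|^2)$. It\^o's formula gives
\[
d\beta=(-\xi Z\Gamma+h)\,dt+\la p+Sw,d\zeta^1\ra,
\]
where $h=\la p+Sw,\,f-J_{\hat x}w-Aw-B(w,w)\ra+\frac12\tr(SQ)$. By D2,
\[
|h|\le C\big(1+\|w\|^2+(1+|w|)(|\hat x|\,\|w\|+|w|^{1/2}\|w\|^{3/2})\big),
\]
so $\Av(|h|)\le C$ by Young's inequality and Lemma \ref{lem:bounds}.

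By Lemma \ref{lem:eta} and the Cauchy--Schwarz inequality we can choose $\eta$ so that $\Av(|1-\eta Z|\,|\Gamma|)\le\eps/2$. Integrating by parts,
\[
\xi\int_0^t\eta Z\Gamma\,ds=-[\eta\beta]_0^t+\int_0^t(\dot\eta\beta+\eta h)\,ds+\int_0^t\eta\,\la p+Sw,d\zeta^1\ra .
\]
The first and last terms on the right are $o(t)$. Thus $\Av(\eta Z\Gamma)\le C_\eps/\xi$, which is at most $\eps/2$ for large $\xi$.
\end{proof}

The next lemma will be used to check R2.

\begin{lemma}\label{lem:wiener}
Let $z_s$, $s\ge0$, be a solution of $\dot z_s=Jz_s$, continuous in $V$, with $R^{-1}\int_0^R\la z_0,z_s\ra^2ds\to0$ as $R\to\infty$. Then $\la v,z_0\ra^2$ is non-resonant. If a closed subspace of $H$, with orthogonal projection $P_c$, has an orthonormal basis of such vectors $z_0$, then $|P_cv|^2$ is non-resonant.
\end{lemma}
\begin{proof}
Let $Sv=2\int_0^R(1-s/R)\la v,z_s\ra z_s\,ds$. Since $\frac{d}{ds}\la v,z_s\ra=-\la Jv,z_s\ra$, an integration by parts gives
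\begin{equation}\label{eq:wiener}
\la Sv,Jv\ra=\la v,z_0\ra^2-\frac1R\int_0^R\la v,z_s\ra^2ds .
\end{equation}
In particular $S$ is a corrector. By skewness $\la z_s,z_{s'}\ra$ depends only on $|s-s'|$. So the squared Hilbert--Schmidt norm of the last form in \eqref{eq:wiener} is
\[
\frac1{R^2}\int_0^R\!\!\int_0^R\la z_s,z_{s'}\ra^2\,ds\,ds'\le\frac2R\int_0^R\la z_0,z_s\ra^2ds\longrightarrow0 .
\]
The second claim follows because $V$ embeds compactly in $H$, so that the expansion of $|P_cv|^2$ in the basis converges uniformly on the unit ball of $V$.
\end{proof}

\subsection{Localization of the orbits}

\begin{proposition}\label{prop:loc}
Assume also D3 and R2, and let $\eps>0$. There are a finite dimensional subspace $N\subset\ker J$ and a constant $C_\eps$ with the following property. For all large $\xi$ and every initial condition, there is almost surely a path $k_t\in N$ with
\[
|k_t|+|\dot k_t|\le C_\eps,\qquad \Av(|w-k|^4)\le\eps .
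\]
\end{proposition}
\begin{proof}
We use the inequality $\Av(|u|^4)\le\Av(|u|^2)^{1/2}\Av(|u|^6)^{1/2}$ twice, together with Lemma \ref{lem:bounds}, to pass from second to fourth powers.

\emph{First case: $\zeta^1=0$.} Let $k$ be the $V$-orthogonal projection of $A^{-1}f$ on $\ker J$. Then $F=f-Ak\in V'$ vanishes on $\ker J$. Using $J_xk=0$ and D2 we get
\[
\frac12\frac d{dt}|w-k|^2+\|w-k\|^2=\la F,w\ra+\la B(w,w),k\ra .
\]
The range of the adjoint of $J:V\to H$ is dense in the annihilator of $\ker J$, and $V$ is dense in $H$. So for every $\delta>0$ there is $p\in V$ with $|\la F,v\ra-\la p,Jv\ra|\le\delta\|v\|$ on $V$. By D3 and Lemma \ref{lem:avg}, $\Av(\|w-k\|^2)\le C\delta$ for large $\xi$. The constant path $k$ has the required property.

\emph{Second case: $\dist_H(v,\ker J)^2$ is non-resonant.} Let $P$ be the orthogonal projection on the closure of $\ker J$ in $H$. By compactness there is a finite dimensional $N\subset\ker J$ whose projection satisfies $|Pv-P_Nv|^2\le\delta\|v\|^2$. Put $u=P_Nw$. By Lemma \ref{lem:avg}, $\Av(|w-u|^2)\le C\delta$ for large $\xi$. As $|w-u|\le|w|$, we obtain $\Av(|w-u|^4)\le C\sqrt\delta$.

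It remains to regularize $u$ in time. Let $\pi$ be the nearest point projection on the ball of radius $R$ in $N$. Then $\Av(|u-\pi(u)|^4)\le\Av(|w|^6)/R^2$. By D3 we have $P_NJ_xw=0$, so $du=h\,dt+P_Nd\zeta^1$ with $\Av(|h|)\le C_N$. Define $k_t=\theta^{-1}\int_t^{t+\theta}\pi(u_s)\,ds$, so that $|k|\le R$ and $|\dot k|\le2R/\theta$. We have
\[
|\pi(u_t)-k_t|\le\int_t^{t+\theta}|h|\,ds+\sup_{0\le s\le\theta}|\zeta^1_{t+s}-\zeta^1_t| .
\]
By the ergodic theorem for the increments of $\zeta^1$,
\[
\Av(|\pi(u)-k|^4)\le8R^3(C_N\theta+C\sqrt\theta).
\]
We conclude by choosing $\delta$, then $R$, then $\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $(x,w)$ and $(x',w')$ be two solutions, and put $\alpha=x-x'$, $v=w-w'$. The noise cancels, and
\begin{equation}\label{eq:diff}
\begin{gathered}
\dot v+\xi ZJv+J_{\hat x'}v+J_\alpha w+Av+B(w',v)+B(v,w)=0,\\
|\dot\alpha+\gamma\alpha|\le C(1+|w|+|w'|)\,|v| .
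\end{gathered}
\end{equation}
A solution of the linearized equation satisfies \eqref{eq:diff} with $(x',w')=(x,w)$, so we treat both cases together. Fix $0<\delta<1/4$ and let $E=|v|^2+\delta^2|\alpha|^2$.

\emph{Step 1: the energy estimate.} Let $k$ be the path of Proposition \ref{prop:loc} for the solution $(x,w)$, with $\eps$ to be chosen, and let $u=w-k$. By D2 and $J_\alpha k=0$,
\[
\frac12\frac d{dt}|v|^2+\|v\|^2=\la J_\alpha v,u\ra+\la B(v,v),u\ra+\la B(v,v),k\ra .
\]
The first two terms on the right are at most
\[
C|u|\big(|\alpha|\,\|v\|+|v|^{1/2}\|v\|^{3/2}\big)\le\delta\|v\|^2+C_\delta(|u|^2+|u|^4)E .
\]
Since $\delta|\alpha||v|\le E$, we obtain
\begin{equation}\label{eq:step1}
\tfrac12\dot E\le-(1-\delta)\|v\|^2-\gamma\delta^2|\alpha|^2+\la B(v,v),k\ra+m_1E,
\end{equation}
where $m_1=C\delta(1+|w|+|w'|)+C_\delta(|u|^2+|u|^4)$. We choose $\eps$ so that $\Av(m_1)\le C\delta$, with $C$ independent of $\delta$. This fixes the space $N$ and the bound on $|k|+|\dot k|$.

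\emph{Step 2: the corrector.} The term $\la B(v,v),k\ra$ is not small, and we remove it by changing the norm. Apply D3 to each vector of a basis of $N$, and combine the correctors linearly with the coordinates of $k_t$. We obtain correctors $S_t$ such that
\begin{equation}\label{eq:step2}
|\la B(v,v),k_t\ra-\la S_tv,Jv\ra|\le\delta\|v\|^2,\qquad|\la S_tv,Jv\ra|\le C_1|v|^2 .
\end{equation}
The constant $C_1$, and bounds for $S_t$ and $\dot S_t$ on $H$ and on $V$, can be taken independent of $t$ and $\xi$. By Lemma \ref{lem:eta} choose $\eta$ so that $m_2=C_1|1-\eta Z|$ has $\Av(m_2)\le\delta$. Define
\[
\mathcal E=E+\frac{\eta_t}{\xi}\la S_tv,v\ra .
\]
For large $\xi$ we have $|\mathcal E-E|\le\delta E$. By \eqref{eq:diff},
\begin{equation}\label{eq:step3}
\frac12\frac d{dt}\Big(\frac{\eta}{\xi}\la Sv,v\ra\Big)=-\eta Z\la Sv,Jv\ra+\frac{\mathcal R}{\xi},
\end{equation}
where
\[
\mathcal R=\tfrac12\la(\dot\eta S+\eta\dot S)v,v\ra-\eta\,\la Sv,\,J_{\hat x'}v+J_\alpha w+Av+B(w',v)+B(v,w)\ra .
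\]
The term with $A$ is bounded by a multiple of $\|v\|^2$, because $S$ is bounded on $V$. The other terms are bounded by a multiple of
\[
|v|^2+|\alpha|\,|v|\,\|w\|+(|\hat x'|+\|w\|+\|w'\|)\,|v|\,\|v\| .
\]
Therefore $|\mathcal R|\le C_2(\|v\|^2+m_3E)$ with $m_3=1+|\hat x'|^2+\|w\|^2+\|w'\|^2$. Here $C_2$ depends on our choices but not on $\xi$, and $\Av(m_3)\le C$ by Lemma \ref{lem:bounds}.

\emph{Step 3: conclusion.} Take $\xi\ge C_2/\delta$. Adding \eqref{eq:step1} and \eqref{eq:step3} and using \eqref{eq:step2}, we get
\begin{align*}
\tfrac12\dot{\mathcal E}&\le-(1-3\delta)\|v\|^2-\gamma\delta^2|\alpha|^2+(m_1+m_2+\delta m_3)E\\
&\le\Big(-\frac{1-3\delta}{1+\delta}\min(\gamma,\kappa)+2(m_1+m_2+\delta m_3)\Big)\mathcal E .
\end{align*}
The time average of the bracket is at most $-\min(\gamma,\kappa)+C\delta$, with $C$ independent of $\delta$. For small $\delta$ this is less than $-r$, and Gronwall's lemma gives the convergence of the two solutions. In the linearized case the bracket does not depend on the initial value of $(\alpha,v)$, so the same bound holds for $\|D_t\|$. \qed

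\section{Consequences for the models}\label{sec:models}

\subsection{The Lorenz system: large noise limit}
With $w=(y,z-\rho)$, the Lorenz system has the form \eqref{eq:system}, where
\[
\gamma=\sigma,\quad g(w)=\sigma w_1,\quad Jw=(w_2,-w_1),\quad A=\mathrm{diag}(1,b),\quad B=0,\quad f=(0,-b\rho).
\]
Since $\ker J=0$, Theorem \ref{thm:main} applies when there is no noise on $y$ and $z$. Proposition \ref{prop:loc} then shows that the orbits concentrate on the line $y=0$, $z=\rho$. With noise on $y$ and $z$ hypothesis R2 fails, but a linear corrector takes its place.

\begin{proof}[Proof of Theorem \ref{thm:lorenz}(1)]
In the notation of Section \ref{sec:proof},
\[
\dot\alpha=-\sigma\alpha+\sigma v_1,\qquad \dot v_2=x'v_1+\alpha w_1-bv_2,\qquad \frac d{dt}|v|\le-\min(1,b)|v|+|w|\,|\alpha| .
\]
Fix $\delta>0$ and choose $\eta$ with $\Av(|1-\eta Z|)\le\delta^2$. Put
\[
\tilde\alpha=\alpha-\sigma\eta v_2/\xi,\qquad \mathcal N=|\tilde\alpha|+\delta|v| .
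\]
For large $\xi$ we have $|\alpha-\tilde\alpha|\le\delta|v|$, so $|\alpha|\le\mathcal N$ and $\mathcal N$ is comparable to $|\alpha|+|v|$. Since $x'=\xi Z+\hat x'$,
\[
\big|\dot{\tilde\alpha}+\sigma\tilde\alpha-\sigma(1-\eta Z)v_1\big|\le\frac{C_\delta}{\xi}(1+|w|+|\hat x'|)\,\mathcal N .
\]
Hence
\[
\dot{\mathcal N}\le\Big(-\min(\sigma,1,b)+\delta|w|+\frac\sigma\delta|1-\eta Z|+\frac{C_\delta}\xi(1+|w|+|\hat x'|)\Big)\mathcal N .
\]
By Lemma \ref{lem:bounds}, which does not use R2, the average of the bracket is at most $-\min(\sigma,1,b)+C\delta$ for large $\xi$.
\end{proof}

\subsection{The Lorenz system: small kicks}
Tucker \cite{Tu} proved that at the classical parameters the flow $\Phi_t$ has a singular hyperbolic attractor $\Lambda$; see also \cite{AP}. We use the following properties. The set $\Lambda$ is compact, invariant and attracting. Over $\Lambda$ there is a continuous invariant dominated splitting $E^s\oplus E^{cu}$, where $E^s$ is a contracted line and $D\Phi_t$ expands area in the plane $E^{cu}$ at a uniform exponential rate.

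\begin{proof}[Proof of Theorem \ref{thm:lorenz}(2)]
Extend the splitting continuously to a neighbourhood of $\Lambda$. Let $\mathcal C_p$ be the set of planes that are graphs of linear maps $E^{cu}_p\to E^s_p$ of norm at most $1$. Take a large multiple $t_0$ of $\tau$. For $p\in\Lambda$, the map $D\Phi_{t_0}(p)$ sends $\mathcal C_p$ into the interior of $\mathcal C_{\Phi_{t_0}(p)}$, and multiplies area on these planes by at least $4$.

By compactness there are $\delta>0$ and a neighbourhood $U$ of $\Lambda$ with the following property. If $p,p'\in U$, $|p'-\Phi_{t_0}(p)|<\delta$ and $\|D-D\Phi_{t_0}(p)\|<\delta$, then $D$ maps $\mathcal C_p$ into $\mathcal C_{p'}$ and multiplies area by at least $2$. As $\Lambda$ is attracting, we can take $U$ open and bounded with $\Phi_{t_0}(\overline U)\subset U$.

The kicks are bounded. So for small $\xi$ every realization of the random time-$t_0$ map sends $U$ into $U$, and is $\delta$-close to $\Phi_{t_0}$ in $C^1(U)$. Thus $\|D_{nt_0}\|^2\ge2^n$, and we can take $\lambda_0=(\log2)/(2t_0)$.
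\end{proof}

\subsection{The Lorenz system: white noise}
We now prove Theorem \ref{thm:lorenz}(3). In the coordinates
\[
p=\big(x/\sqrt\rho,\ \sigma y/\rho,\ \sigma(z-\rho)/\rho\big),
\]
and with $\xi=c\sqrt\rho$, the equation is $dp=F(p)\,dt+c\,e_1dL$, where $F=\sqrt\rho\,F_0+F_1$ and
\[
F_0=(p_2,\,-p_1p_3,\,p_1p_2),\qquad F_1=(-\sigma p_1,\,-p_2,\,-bp_3-b\sigma).
\]
The field $F_0$ has the first integrals
\[
R=(p_2^2+p_3^2)^{1/2},\qquad I=p_1^2/2-p_3,\qquad W=p_1^2+p_2^2+(p_3-1)^2 .
\]
Consequently the generator satisfies $\mathcal LW^n\le C_n-c_nW^n$, with positive constants independent of $\rho$. So stationary measures exist, and all their moments are bounded uniformly in $\rho$.

\begin{lemma}
For all $\rho,\xi>0$ the stationary measure is unique.
\end{lemma}
\begin{proof}
We check H\"ormander's condition in the coordinates $(x,w)$. The drift is $X_0=\sigma(w_1-x)\partial_x+xY+G$, where $Y=-Jw$ and $G=f-Aw$ are fields on the $w$ plane. Let $X_2=[\partial_x,X_0]=-\sigma\partial_x+Y$. For $n\ge1$ we have $\ad_{X_2}^nX_0=\ad_Y^nG$ modulo multiples of $\partial_x$ and $X_2$.

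On linear fields $\ad_Y$ is diagonalizable with eigenvalues $0,\pm2i$. On constant fields it is a rotation by a right angle. Since $f\neq0$, the fields $\ad_Y(\ad_Y^2+4)G$ and $\ad_Y^2(\ad_Y^2+4)G$ are constant and independent. So the parabolic H\"ormander condition holds everywhere, and the semigroup is strong Feller \cite{IK}. Distinct ergodic measures therefore have disjoint supports.

A control can bring $x$ to $0$ and hold it there, and then $(y,z)\to0$. By the support theorem, the origin lies in the support of every stationary measure.
\end{proof}

By Kingman's theorem, $t^{-1}\log\|D_t\|$ converges to a constant $\lambda_\rho(\xi)$, almost surely and in mean, when the initial law is stationary.

We lift $F$ to $\R^3\times S^2$ by setting $\tilde F(p,v)=(F,\ DF\,v-\la DF\,v,v\ra v)$. The lifted process has drift $\tilde F$ and the same noise. Note that
\[
-\dv\tilde F=3\la DF\,v,v\ra+2(\sigma+1+b).
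\]
The next lemma is a weak form of the Fisher information identity of \cite{BBP}.

\begin{lemma}\label{lem:fisher}
The lifted process has a stationary measure $m_\rho$ such that, for all $\phi\in C_c^\infty(\R^3\times S^2)$,
\[
\frac{c^2}2\Big(\int\partial_1\phi\,dm_\rho\Big)^2\le\big(3\lambda_\rho(c\sqrt\rho)+2(\sigma+1+b)\big)\int\phi^2\,dm_\rho .
\]
\end{lemma}
\begin{proof}
Add $\delta$ times the Laplacian of $\R^3\times S^2$ to the generator, with $0<\delta\le1$. The new process has a smooth positive stationary density $u$, with moments bounded uniformly in $\delta$. It solves $\dv(a\nabla u)=\dv(u\tilde F)$, where $a=\frac{c^2}2e_1\otimes e_1+\delta\,\mathrm{Id}$.

Let $\chi\in C_c^\infty(0,\infty)$ with $0\le\chi\le1$, and define $\Psi$ by $\Psi''(s)=\chi(s)/s$ and $\Psi(0)=\Psi'(0)=0$. Multiplying the equation by $\Psi'(u)$ gives
\[
\Psi''(u)\la a\nabla u,\nabla u\ra+(u\Psi'(u)-\Psi(u))\dv\tilde F=\dv\big(a\nabla\Psi(u)-\Psi(u)\tilde F\big).
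\]
Integrate against cutoff functions increasing to $1$. The right side contributes nothing in the limit, because $0\le\Psi(u)\le C_\chi u$. Since $s\Psi'(s)-\Psi(s)=\int_0^s\chi$, letting $\chi$ increase to $1$ yields
\[
\frac{c^2}2\int\frac{(\partial_1u)^2}u\le\int\frac{\la a\nabla u,\nabla u\ra}{u}=-\int u\dv\tilde F .
\]
By the Cauchy--Schwarz inequality,
\[
\frac{c^2}2\Big(\int u\,\partial_1\phi\Big)^2\le\Big(-\int u\dv\tilde F\Big)\int u\,\phi^2 .
\]
Let $m_\rho$ be a weak limit as $\delta\to0$. It is stationary for the lifted process, and the inequality passes to the limit by the moment bounds. Finally, for the process started with law $m_\rho$,
\[
\int\la DF\,v,v\ra\,dm_\rho=\frac1t\,\Ex\log|D_tv|\le\frac1t\,\Ex\log\|D_t\|\longrightarrow\lambda_\rho(c\sqrt\rho).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lorenz}(3)]
Suppose that $\lambda_\rho(c\sqrt\rho)$ is bounded above along a sequence $\rho\to\infty$, and let the probability $m$ be a weak limit of the $m_\rho$. Then
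\begin{equation}\label{eq:fisher}
\Big(\int\partial_1\phi\,dm\Big)^2\le C\int\phi^2\,dm\qquad\text{for all }\phi\in C_c^\infty .
\end{equation}
Dividing the stationarity equation by $\sqrt\rho$, we see that $m$ is invariant under the lift of the flow $\Phi^0_t$ of $F_0$. We show first that $m$ is carried by $\{R=0\}$, and then that this is impossible.

\emph{Step 1: null sets.} By \eqref{eq:fisher}, translating $m$ by $se_1$ changes it by $O(|s|)$ in total variation. Suppose a Borel set $\mathcal B$ meets every line parallel to $e_1$ in a countable set. By Fubini's theorem $m(\mathcal B+se_1)=0$ for almost every $s$. Hence $m(\mathcal B)=0$.

\emph{Step 2: shear.} On a cylinder where $R>0$ is constant, the field $F_0$ is a pendulum: if $(p_2,p_3)=R(-\sin\varphi,\cos\varphi)$, then $\dot\varphi=p_1$ and $\dot p_1=-R\sin\varphi$. The equilibria and the separatrices $\{I=R\}$ are null by Step 1. The other orbits are periodic, with period
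\[
\mathcal T=R^{-1/2}\Theta(j),\qquad j=I/R .
\]
The function $\Theta$ is analytic on $(-1,1)\cup(1,\infty)$, and is comparable to $\log(1/|j-1|)$ near $1$. Each periodic orbit spends zero time in $\{p_2=0\}$. So, by invariance, $p_2\ne0$ almost everywhere on $\{R>0\}$.

Differentiating $\Phi^0_{n\mathcal T(p)}(p)=p$ gives $D\Phi^0_{n\mathcal T}\,v=v-n\,d\mathcal T(v)F_0$. If $d\mathcal T(v)\neq0$, then $|D\Phi^0_tv|\to\infty$, while $d\mathcal T(D\Phi^0_tv)$ is constant. So $d\mathcal T$ tends to zero on the normalized vector, and $(p,v)$ is not recurrent. By Poincar\'e recurrence, $d\mathcal T_p(v)=0$ almost everywhere on $\{R>0\}$.

\emph{Step 3: $m\{R>0\}=0$.} Fix $p_2\ne0$, $p_3$ and $v\in S^2$. By Steps 1 and 2, it suffices to show that $d\mathcal T_p(v)=0$ for only countably many $p_1$. We have $j=1$ at the two points $p_1=\pm\sqrt{2(R+p_3)}\neq0$, which cut the line into three intervals. On each of them
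\[
d\log\mathcal T(v)=\frac{\Theta'(j)}{\Theta(j)}\,dj(v)-\frac{dR(v)}{2R},\qquad dj(v)=\frac{p_1v_1-v_3-j\,dR(v)}{R},
\]
is analytic in $p_1$. Here $dj(v)$ is a polynomial in $p_1$ and $dR(v)$ is a constant. Suppose that $d\log\mathcal T(v)$ vanishes identically on one of the intervals.

If $dR(v)=0$, then $dj(v)$ vanishes identically, so $v_1=v_3=0$. But then $dR(v)=p_2v_2/R\ne0$, a contradiction.

If $dR(v)\neq0$, then the derivative of $\log\Theta(j(p_1))$ is a rational function of $p_1$. Let $s$ be the distance to a finite endpoint of the interval. As $s\to0$, the function $|\log\Theta|$ is then either bounded or at least a positive multiple of $\log(1/s)$. This contradicts $\log\Theta=\log\log(1/s)+O(1)$.

\emph{Step 4: the axis.} Since $F_0$ preserves $I$, the identity $\int\mathcal LI^n\,dm_\rho=0$ does not contain $\rho$. In the limit it reads
\[
\int\Big(\big(\tfrac{c^2}2+b\sigma+bp_3-\sigma p_1^2\big)I^{n-1}+\tfrac{c^2}2(n-1)\,p_1^2I^{n-2}\Big)dm=0 .
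\]
By Step 3 we have $p_3=0$ and $I=p_1^2/2$ almost everywhere, so
\[
\int I^n\,dm=\frac{c^2}{2\sigma}\Big(n-\frac12+\frac{b\sigma}{c^2}\Big)\int I^{n-1}\,dm .
\]
These are the moments of a Gamma law, and they determine it. Hence $|p_1|$ has a density $h(s)$ proportional to $s^{\theta}e^{-\sigma s^2/c^2}$, where $\theta=2b\sigma/c^2\in(0,1]$.

Apply \eqref{eq:fisher} to odd functions of $p_1$, multiplied by a cutoff in $(p_2,p_3)$. We get $(\int\phi h')^2\le C\int\phi^2h$ for all $\phi\in C_c^\infty(0,1)$, and therefore $\int_0^1(h')^2/h<\infty$. This is false, since $(h')^2/h$ is comparable to $s^{\theta-2}$ near $0$.
\end{proof}

\subsection{The Navier--Stokes equations}\label{sec:ns}
Let $G=(-\Delta)^{-1}$ and $K=1-\mu G$. The first eigenspace is spanned by $e_1=e$ on a domain, and by $e_1=\sin y_2$ and $e_2=\cos y_2$ on the torus. In both cases $\{e_i,e_j\}=0$; this is the property that fails on the square torus.

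Let $H$ be the orthogonal complement of the first eigenspace in $L^2$, and let $\Pi$ be the $L^2$ projection on $H$. We give $H$ the scalar product of Arnold and Marchioro,
\[
\la u,v\ra=\int u\,Kv .
\]
The operator $K$ is an isomorphism of $H$ and commutes with $\Delta$. So $|\cdot|$ is equivalent to the $L^2$ norm and $A=-\nu\Delta$ is self-adjoint. The space $V$ is $H\cap H^1_0$, or $H\cap H^1$ on the torus. We use repeatedly that $\int u\{v,z\}$ is antisymmetric in its three arguments.

Write $\omega=\sum x_ie_i+w$ with $w\in H$. Then $\omega-\mu\psi=Kw$, and
\[
\{\psi,\omega\}=\{\psi,Kw\}=\mu^{-1}\sum x_i\{e_i,Kw\}+\{Gw,Kw\}.
\]
The function $\{e_i,Kw\}$ lies in $H$, because $\{e_i,e_j\}=0$. Thus \eqref{eq:ns} has the form \eqref{eq:system}, with
\[
\gamma=\nu\mu<\kappa,\qquad J_iw=\mu^{-1}\{e_i,Kw\},\qquad B(u,v)=\Pi\{Gu,Kv\}.
\]
Each component of $g$ is a constant plus a multiple of $\int Kw\,\{e_i,Gw\}$, so D1 holds. The identities in D2 follow from antisymmetry. The bound on $B$ follows from Agmon's inequality and elliptic regularity, which give $\|\nabla Gu\|_\infty\le C|u|^{1/2}\|u\|^{1/2}$.

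Theorem \ref{thm:ns} now follows from Theorem \ref{thm:main} and the next two lemmas.

\begin{lemma}
Hypothesis D3 holds.
\end{lemma}
\begin{proof}
Let $k\in\ker J$ and $h=Kk$, so that $\{e,h\}=0$. On the torus $h$ depends only on $y_2$, hence $J_2k=0$. We have $\la B(v,v),k\ra=q_h(v)$, where
\[
q_h(v)=\int h\,\{Gv,v\},\qquad|q_h(v)|\le C\|h\|_{L^2}\|v\|^2 .
\]
So it suffices to approximate $h$ in $L^2$ by functions whose form is non-resonant.

Let $\Sigma$ consist of $0$ and the critical values of $e$. It is compact, and null by Sard's theorem. As $e$ is analytic, $\nabla e\ne0$ almost everywhere, so $e^{-1}(\Sigma)$ is null. Each component $U$ of $M\setminus e^{-1}(\Sigma)$ is an annulus fibred by closed level curves of $e$, and on $U$ the function $h$ is a function of $e$. Hence $h$ is an $L^2$ limit of finite sums of functions $\chi(e)1_U$, with $\chi\in C_c^\infty(e(U))$.

Let then $h=\chi(e)1_U$, and put $m=\chi'(e)1_U$. Both are smooth, $\nabla h=m\nabla e$, and $\{e,m\}=0$. The operator $Sv=-K^{-1}\Pi(mv)$ is bounded on $H$ and on $V$. It is symmetric, since $\la Su,v\ra=-\int muv$. Moreover
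\begin{equation}\label{eq:taylor}
\la Sv,Jv\ra=-\frac1{2\mu}\int m\,\{e,v^2\}+\int mv\,\{e,Gv\}=\int v\,\{h,Gv\}=q_h(v).
\end{equation}
The third expression is bounded by $C|v|^2$, so $S$ is a corrector.
\end{proof}

\begin{lemma}
On the torus the form $\dist_H(v,\ker J)^2$ is non-resonant.
\end{lemma}
\begin{proof}
The orthogonal complement of $\ker J$ is the sum of the spaces $H_n$ of functions $\mathrm{Re}(e^{ily_1}w(y_2))$, where $l=n/a$ and $n\ge1$. The operator $J=\cos y_2\,\partial_1K$ is bounded on $H_n$ and on $H_n\cap V$. By Wiener's theorem on continuous measures and Lemma \ref{lem:wiener}, it suffices to show that its complexification has no eigenvalue there. This is known \cite{LX}, and we recall the argument.

Suppose $\cos y\,Kw=cw$ with $w\in L^2$ and $c$ real. Here $Kw=w-\phi$, where $w=l^2\phi-\phi''$ and $l>1$. The Fourier multipliers of $K$ lie in $(0,1)$, so $w=0$ if $c=0$ or $|c|\ge1$.

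If $0<|c|<1$, put $U=\cos y-c$. Then $Uw=\phi\cos y$, so the $C^1$ function $\phi$ vanishes at the two zeros of $U$. On each arc between them $\chi=\phi/U$ is bounded and solves $(U^2\chi')'=l^2U^2\chi$. Also $U^2\chi'=U\phi'-U'\phi$ vanishes at the endpoints. Multiplying by $\bar\chi$ and integrating gives $\int U^2(|\chi'|^2+l^2|\chi|^2)=0$. Thus $w=0$.
\end{proof}

The following example shows that the exponent can change sign. Its stationary measure is carried by shear flows, so positivity expresses their instability; we do not claim chaos for typical initial data.

\begin{proposition}\label{prop:sign}
On the torus let $\nu>0$, $\zeta=0$, and let $L$ be white noise. There is a smooth $f$ such that, for some arbitrarily small $\xi>0$, equation \eqref{eq:ns} has a stationary measure with positive top Lyapunov exponent.
\end{proposition}
\begin{proof}
Take an integer $n>1/a$ and $f=\nu n^2F\sin ny_2$. For large $F$ the steady state $F\sin ny_2$ is linearly unstable \cite{MS}. The process $F\sin ny_2+\xi Z^*_t\sin y_2$ is a stationary solution of \eqref{eq:ns}. The operator $D_t(\xi)$ along it extends to an entire function of $\xi\in\mathbb C$, and the energy estimate gives $\log\|D_t(\xi)\|\le C\int_0^t(1+|\xi Z_s^*|^2)\,ds$.

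So the functions $2^{-j}\Ex\log\|D_{2^j}(\xi)\|$ are subharmonic. They decrease to the exponent $\lambda(\xi)$, which is therefore subharmonic, and $\lambda(0)>0$. A segment is not thin at its endpoint \cite[Section 3.8]{Ra}, hence $\limsup_{\xi\to0^+}\lambda(\xi)=\lambda(0)$.
\end{proof}

\subsection{Rayleigh--B\'enard convection}
Theorem \ref{thm:main} does not apply directly to \eqref{eq:rb}, because the temperature develops boundary layers as $\xi$ grows. We prove localization in $L^4$ instead. We write $\|\cdot\|_p$ for the $L^p$ norm, and $o(1)$ for a deterministic bound that tends to $0$ as $\xi\to\infty$.

Decompose $\omega=xe+w$ as in Subsection \ref{sec:ns}, with $\nu=\mathrm{Pr}$. The elliptic estimates hold on the rectangle by odd reflection. Testing the temperature equation with $(\pm T-1/2)_+$ shows that these functions tend to $0$ in $L^2$. Moreover
\begin{equation}\label{eq:rbw}
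\frac12\frac d{dt}|w|^2+\|w\|^2\le C\|T\|_2\|w\|,\qquad|\dot{\hat x}+\gamma\hat x|\le C(|w|^2+\|T\|_2).
\end{equation}
Hence $\|T\|_2+|w|+|\hat x|\le C$ for all large times.

\begin{lemma}\label{lem:rb}
$\Av(\|T\|_4^2+\|w\|^2)=o(1)$.
\end{lemma}
\begin{proof}
Let $T^\circ$ solve $\partial_tT^\circ+\mu^{-1}x\{e,T^\circ\}=\Delta T^\circ$, with the boundary conditions of $T$ and initial value $1/2-y_2$. Then $|T^\circ|\le1/2$. The rotation by $\pi$ about the centre of $M$ preserves $e$ and changes the sign of $T^\circ$. So $T^\circ$ is orthogonal to every function of $e$.

We claim that
\begin{equation}\label{eq:weak}
\Av\Big(\Big(\int T^\circ z\Big)^2\Big)=o(1)\qquad\text{for each }z\in L^2 .
\end{equation}
On $\{0<e<1\}$ choose an angle variable $\varphi$ in which $\mu^{-1}\{e,\cdot\}=\varpi(e)\partial_\varphi$. The frequency $\varpi$ is analytic and tends to $0$ as $e\to0$, so it is not constant. By density it suffices to prove \eqref{eq:weak} for $z=\chi(e)\cos(n\varphi+\varphi_0)$, with $n\ge1$ and $\chi\in C_c^\infty(0,1)$.

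Let $z_s=\chi(e)\cos(n\varphi+\varphi_0+n\varpi(e)s)$. By the Riemann--Lebesgue lemma, $\int z\,z_s\to0$. Following the proof of Lemma \ref{lem:wiener}, put $a(s)=(\int T^\circ z_s)^2$ and
\[
\beta=\int_0^R\Big(1-\frac sR\Big)a(s)\,ds,\qquad\Gamma=a(0)-\frac1R\int_0^Ra(s)\,ds .
\]
The Hilbert--Schmidt bound in that proof shows that $|\Gamma-a(0)|\le\eps$ for large $R$. The $z_s$ are smooth with compact support in $M$, so $\int T^\circ\Delta z_s$ is bounded for $s\le R$. Therefore
\[
|\dot\beta+\xi Z\Gamma|\le C_R(1+|\hat x|).
\]
Both $\beta$ and $\Gamma$ are bounded. Multiplying by $\eta$ and integrating by parts, as in Lemma \ref{lem:avg}, gives $\Av(\Gamma)\le\eps$ for large $\xi$. This proves \eqref{eq:weak}.

Next take a cutoff $\chi=\chi(e)$ with $0\le\chi\le1$, compactly supported in $M$, and with $\|1-\chi\|_2\le\eps$. Since $\{e,\chi\}=0$,
\[
\frac12\frac d{dt}\int\chi^2(T^\circ)^2+\int\chi^2|\nabla T^\circ|^2=\frac12\int(T^\circ)^2\Delta(\chi^2),
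\]
so $\Av(\|\nabla(\chi T^\circ)\|_2^2)\le C_\chi$. Expand $\chi T^\circ$ in Dirichlet eigenfunctions. This bound controls the high modes, and \eqref{eq:weak} controls the finitely many others. Hence $\Av(\|\chi T^\circ\|_2^2)=o(1)$. As $\eps$ is arbitrary and $T^\circ$ is bounded, $\Av(\|T^\circ\|_4^2)=o(1)$.

Finally $\theta=T-T^\circ$ has homogeneous boundary conditions, and solves
\[
\partial_t\theta+\{\psi,\theta\}+\{Gw,T^\circ\}=\Delta\theta .
\]
Thus
\[
\frac12\frac d{dt}\|\theta\|_2^2+\|\nabla\theta\|_2^2=\int T^\circ\{Gw,\theta\}\le C\|T^\circ\|_4\,|w|\,\|\nabla\theta\|_2 .
\]
So $\Av(\|\nabla\theta\|_2^2)=o(1)$, and Sobolev's inequality gives $\Av(\|T\|_4^2)=o(1)$. The bound on $w$ follows from \eqref{eq:rbw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rb}]
Let $(\alpha,v,\vartheta)$ be the difference between $(x,w,T)$ and another solution, or a solution of the linearized equation. For large times,
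\begin{align*}
\tfrac12\tfrac d{dt}\|\vartheta\|_2^2+\|\nabla\vartheta\|_2^2&\le C\|T\|_4\,(|\alpha|+|v|)\,\|\nabla\vartheta\|_2,\\
\tfrac12\tfrac d{dt}|v|^2+\|v\|^2&\le C|w|\big(|\alpha|\,\|v\|+|v|^{1/2}\|v\|^{3/2}\big)+C\|\vartheta\|_2\|v\|,\\
\tfrac12\tfrac d{dt}\alpha^2+\gamma\alpha^2&\le C|\alpha|\,(|v|+\|\vartheta\|_2).
\end{align*}
At earlier times they hold with a constant that depends on the two solutions. Let $E=\|\vartheta\|_2^2+\delta^2|v|^2+\delta^4\alpha^2$. The inequalities of Young and Poincar\'e give, for large times,
\[
\tfrac12\dot E\le\big(-2r+C\delta+C_\delta(\|T\|_4^2+|w|^2)\big)E,\qquad r=\tfrac14\min(\pi^2,\gamma).
\]
Choose $\delta$ with $C\delta\le r/2$. By Lemma \ref{lem:rb}, the average of the bracket is at most $-r$ for large $\xi$, and Gronwall's lemma completes the proof.
\end{proof}

\end{document}
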